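\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ofrak}{\mathfrak{o}}
\newcommand{\mfrak}{\mathfrak{m}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\sQ}{{}^*\Q}
\newcommand{\sZ}{{}^*\Z}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Jac}{\operatorname{Jac}}

\title{Note on a conjecture of Siegel.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Three years after his pseudonymous letter on $y^2=f(x)$, Siegel conjectured that the number of integer points on a curve $f(x,y)=0$ of positive genus can be bounded in terms of the number of coefficients of $f$ alone. This fails in genus one. Mueller and Schmidt, counting only nonzero coefficients, proved a version for Thue equations.

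We treat all curves of genus at least two. Let $K$ be a number field, and let $f\in K[x,y]$ be absolutely irreducible with $k$ nonzero terms, defining a curve $C_f$ of genus at least two. We prove unconditionally that
$$\#\{(x,y)\in K^2: f(x,y)=0\}\ll_{k,[K:\Q]}2^{\rank\Jac(C_f)(K)}.$$
We then show that Vojta's conjecture, proofs of which have just been announced, removes the factor $2^{\rank}$. It therefore implies Siegel's conjecture in genus at least two, even for rational points.

Earlier uniform bounds for general curves, conditional or not, grow with the genus. To avoid this we treat the exponents of $f$ as parameters: $p$-adic ones for the first result, infinitely large ones for the second.
\end{abstract}

\section{Introduction.}

In his memoir on integral points \cite{siegel}, Siegel suggested that their number admits a bound ``die nur von der Anzahl der Koeffizienten abh\"angt''. Following Mueller and Schmidt \cite{ms}, we count only nonzero coefficients, so that the degree is unrestricted. They recall that cubic Thue equations give counterexamples in genus one, and they bound the number of solutions of a Thue equation $F(x,y)=h$ in terms of $h$ and the number of terms of $F$.

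For general curves the known bounds involve the degree or the genus. Alp\"oge \cite{alpoge}, sharpening Siegel's $1926$ descent, bounds the number of $S$-integral points on $y^2=f(x)$, for $f$ monic of degree $d\ge5$ with $S$-integral coefficients and $S$-unit discriminant, by $2^{\rank}\cdot O(1)^{d^3([K:\Q]+\#S)}$. For any curve $C/K$ of genus $g\geq2$ and Mordell--Weil rank $r$, Dimitrov--Gao--Habegger \cite{dgh} and K\"uhne \cite{kuhne} give $\#C(K)\le c(g)^{1+r}$, and Yu--Yuan--Zhou \cite{yyz} give
\begin{equation}\label{yyz}
\#C(K)\le 10^{13}g^8\Big(1+\frac{5}{4\sqrt g}\Big)^r.
\end{equation}
Some growth in $g$ is unavoidable in such bounds.\footnote{It is also present in the bounds of Stoll \cite{stoll19} and Katz--Rabinoff--Zureick-Brown \cite{krzb} for $r\le g-3$, and in the rank-free bounds deduced from the Bombieri--Lang conjecture by Caporaso--Harris--Mazur \cite{chm} and Pacelli \cite{pacelli}.} We show that the number of terms can take the place of the genus.

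\begin{thm}\label{one}
Let $K$ be a number field of degree at most $\delta$. Let $f\in K[x,y]$ be absolutely irreducible with at most $k$ nonzero terms. Suppose that the smooth projective model $C_f$ of $f=0$ has genus $g\ge2$, and let $r:=\rank\Jac(C_f)(K)$. Then
$$\#\{(x,y)\in K^2:f(x,y)=0\}\ll_{k,\delta}2^r.$$
If $r\le g-3$, then $2^r$ may be replaced by $r+1$.
\end{thm}

To remove the rank we use Vojta's conjecture \cite{vojta}, but only for rational points over $\Q$ and with empty divisor:
\begin{itemize}
\item[(V)] If $Y/\Q$ is a smooth projective variety, $A$ is ample and $\varepsilon>0$, then $h_{K_Y}\le\varepsilon h_A+O(1)$ on $Y(\Q)$ outside a proper closed subset.
\end{itemize}
Proofs of Vojta's conjecture were announced in December $2026$ by Alp\"oge and a collaborator (see \cite[\S1.4]{turcas}) and in \cite{openai}. We have not checked them, and we keep (V) as a hypothesis.

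Call a point of a variety $X$ \emph{Mordellic} if every positive-dimensional irreducible subvariety of $X_{\Qbar}$ through it is of general type.

\begin{thm}\label{two}
Assume \textup{(V)}. Then, for $K$ and $f$ as in Theorem \ref{one},
$$\#\{(x,y)\in K^2:f(x,y)=0\}\ll_{k,\delta}1.$$
More generally, if $X\subseteq\mathbb{A}^n_K$ is cut out by polynomials with at most $k$ terms in all, then $X(K)$ has $O_{n,k,\delta}(1)$ Mordellic points.
\end{thm}

The second statement contains the first. It also covers every absolutely irreducible $f$ of genus at least two which is built using boundedly many additions and any number of multiplications: introduce a variable for each sum. For varieties of bounded degree, results of this kind are due to Abramovich--Voloch \cite{av} and Abramovich \cite{abr}. The curves $y^2=1+\prod_{i\le m}(x-i)$ over $\Q$ and $y^2=x^m-1$ over $\Q(\zeta_m)$ show that both $k$ and $\delta$ must appear.

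Here is the plan. For Theorem \ref{one} we cover the $p$-adic points of the curve by $O_{k,\delta}(1)$ annuli and points. This is possible because $(1+p\sigma)^m$ is a single power series in $\sigma$ and $m$. On each annulus we run Chabauty's method. The genus drops out because the leading exponents of differentials there obey an analogue of the Weierstrass gap theorem.

For Theorem \ref{two}, note that when $e$ is huge, $x^e$ is an $\ell$-th power times something of negligible height. So the rational points lift to Kummer covers of a variety of bounded degree, over fields with generators of negligible height. By (V) and the fibered power theorem, these covers are not of general type. That forces a $\G_m$-action, which lets us eliminate one huge monomial and induct.

Neither argument, as written, gives an explicit constant.

\section{Acknowledgments.}

The starting point of this note was \cite{alpoge}. Chabauty's method on annuli is due to Stoll \cite{stoll19}, as is the idea of adapting the differential to the disc \cite{stoll06} (see also \cite{kzb}). The $p$-adic treatment of sparse polynomials goes back to Lenstra \cite{lenstra}, and the use of Noetherianity in Lemma \ref{prep} follows Denef--van den Dries \cite{dvdd}. For the toric view of sparse equations see Fuchs--Mantova--Zannier \cite{fmz}. Lemma \ref{height} is in the spirit of Ih \cite{ih}. Proposition \ref{small} refines the fibered power and Galois conjugation arguments of \cite{chm,pacelli,av}.

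\section{Proof of Theorem \ref{one}.}

Fix a prime $p>\max(k,2)$ and an embedding $K\hookrightarrow\C_p$. Its image lies in the compositum $\KK$ of the finitely many extensions of $\Q_p$ of degree at most $\delta$. Let $\ofrak$ be the ring of integers of $\KK$.

\subsection{Points on one annulus.}

Let $X/\C_p$ be a smooth projective connected curve of genus $g$. Let $A\subset X^{\rm an}$ be an open annulus $\alpha<|t|<\beta$. On $A$ write a differential as $\omega=\sum_na_n(\omega)t^n\,dt/t$. For a differential or a Laurent series with coefficients $a_n$, put $|\cdot|_\rho:=\max_n|a_n|\rho^n$.

The radii $\rho_i\in(\alpha,\beta)$ below are always multiplicatively independent modulo $p^\Q$. So for $\omega\ne0$ the maximum defining $|\omega|_{\rho_i}$ is attained at a unique index $n_{\rho_i}(\omega)$, which is nondecreasing in the radius. Likewise, for $\rho_1<\rho_2$,
$$\max(|\omega|_{\rho_1},|\omega|_{\rho_2})=\max_n|a_n(\omega)|w_n,\qquad w_n:=\max(\rho_1^n,\rho_2^n),$$
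is attained at a unique $n$, the \emph{leading exponent} of $\omega$ on $[\rho_1,\rho_2]$. It equals $n_{\rho_2}(\omega)$ if it is $\ge0$, and $n_{\rho_1}(\omega)$ if it is $\le0$.

A $d$-dimensional space of differentials has exactly $d$ leading exponents. Indeed, elements with distinct leading exponents are independent, and having found a leading exponent $n$ we may pass to the hyperplane $a_n=0$ and repeat.

\begin{lem}\label{gaps}
Let $G$ be the set of leading exponents of $H^0(X,\Omega^1)$ on $[\rho_1,\rho_2]$. The $i$-th smallest positive element of $G$, or of $-G$, is at most $2i-1$.
\end{lem}

\begin{proof}
It suffices to show that $\Z_{>0}\setminus G$ is closed under addition. For then, if $n\in G$ and $0<a<n$, one of $a$ and $n-a$ lies in $G$, which gives the bound. For $-G$ replace $t$ by $1/t$.

Let $U$ be the complement in $X^{\rm an}$ of a circle $|t|=\rho$ with $\rho\in p^\Q\cap(\rho_1,\rho_2)$. Then $U\cap A$ consists of an outer and an inner annulus. Write $\phi^+,\phi^-$ for the expansions of a function on these. Consider the pairing
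$$\OO(U\cap A)\times H^0(X,\Omega^1)\to\C_p,\qquad(\phi,\omega)\mapsto a_0(\phi^+\omega)-a_0(\phi^-\omega).$$
It kills $\OO(A)$, and it kills $\OO(U)$ by the residue theorem for wide opens \cite{coleman}. The induced map from $\OO(U\cap A)/(\OO(U)+\OO(A))$ to $H^0(X,\Omega^1)^\vee$ is onto, since the functionals $a_n$ span. Its source injects into the $g$-dimensional space $H^1(X^{\rm an},\OO)$. So it is an isomorphism.

Let $\Sigma$ be the set of $n>0$ for which some $\phi\in\OO(U)$ satisfies
\begin{equation}\label{sigma}
|\phi^+-t^{-n}|_{\rho_2}<\rho_2^{-n},\qquad|\phi^-|_{\rho_1}<\rho_2^{-n}.
\end{equation}
Multiplying functions shows that $\Sigma$ is closed under addition. We claim that $\Sigma=\Z_{>0}\setminus G$.

The functionals $a_j$, $j\in G$, have no common nonzero zero, so they have a dual basis $(\omega_j)_{j\in G}$. Necessarily $\omega_j$ has leading exponent $j$. If $n\in\Sigma\cap G$, then $|a_0(\phi^+\omega_n)|=1>|a_0(\phi^-\omega_n)|$, contradicting the residue theorem.

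Conversely let $n>0$ lie outside $G$. Write
$$t^{-n}-\sum_{j\in G}a_n(\omega_j)t^{-j}=\chi^+-\chi^-,$$
where $\chi^+$ consists of the terms of degree $\le0$. Since $|a_n(\omega_j)|w_n<w_j$, the pair $\chi^\pm$ satisfies the inequalities \eqref{sigma}. It pairs to zero with every $\omega_j$. Hence $\phi^\pm=\chi^\pm+\psi$ for some $\phi\in\OO(U)$ and $\psi\in\OO(A)$, and we may take $\psi$ without constant term.

Let $M:=\max(|\phi^+|_{\rho_2},|\phi^-|_{\rho_1})$. By the maximum principle, $|\phi|\le M$ outside $\rho_1<|t|<\rho_2$. The terms of $\psi$ of positive degree are those of $\phi^+$, and its terms of negative degree are those of $\phi^-$. Bounding them at a radius larger than $\rho_2$, respectively smaller than $\rho_1$, we get $|\psi|_{\rho_1},|\psi|_{\rho_2}\le cM$ for some $c<1$. Thus $M\le\max(\rho_2^{-n},cM)$, so $M\le\rho_2^{-n}$. Therefore $\phi$ satisfies \eqref{sigma}.
\end{proof}

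\begin{lem}\label{windows}
Let $V\subseteq H^0(X,\Omega^1)$ have codimension at most $e<g$, and let $\rho_0<\rho_1<\rho_2<\rho_3$. There are $i\in\{0,1,2\}$ and $0\ne\omega\in V$ with $|n_{\rho_i}(\omega)|,|n_{\rho_{i+1}}(\omega)|\le4e+1$.
\end{lem}

\begin{proof}
A nonzero $n_{\rho_i}(\omega)$ is the leading exponent on a short interval with endpoint $\rho_i$. So $|n_{\rho_i}(\omega)|\le2g-1$ always, and we may assume $g>2e$. Let $G$ be as in Lemma \ref{gaps}. All but at most $e$ of its elements are attained on $V$.

Suppose $G$ has more than $e$ elements of each sign. Then there are $\omega',\omega''\in V$ with leading exponents in $[1,2e+1]$ and $[-2e-1,-1]$ respectively. We have $|\omega'|_{\rho_2}>|\omega'|_{\rho_1}$ and $|\omega''|_{\rho_1}>|\omega''|_{\rho_2}$. After scaling, $\omega'$ is thus the larger of the two at $\rho_2$, and $\omega''$ is the larger at $\rho_1$. Take $\omega=\omega'+\omega''$ and $i=1$.

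Otherwise, by symmetry, $G$ has at most $e$ positive elements. Let $V'\subseteq V$ be defined by $a_j=0$ for these elements $j$. It has codimension at most $2e<g$ in $H^0(X,\Omega^1)$. Every nonzero $\omega\in V'$ has $n_{\rho_0}(\omega)\le n_{\rho_1}(\omega)\le0$, so its leading exponent on $[\rho_0,\rho_1]$ is $n_{\rho_0}(\omega)$. Choose $\omega\in V'$ maximizing this exponent. Since $V'$ misses at most $2e$ leading exponents, Lemma \ref{gaps} on $[\rho_0,\rho_1]$ gives $n_{\rho_0}(\omega)\ge-4e-1$. Take $i=0$.
\end{proof}

\begin{prop}\label{annulus}
Let $\LL/\Q_p$ be finite. Let $\Xi\subset A(\C_p)$ be a finite set with $t(\Xi)\subset\LL$ whose differences generate a subgroup of $\Jac(X)(\C_p)$ of rank at most $r\le g-3$. Then $\#\Xi\ll_\LL r+1$.
\end{prop}

\begin{proof}
We may shrink $A$ so that $\alpha,\beta\in p^\Q$. By \cite[\S7]{stoll19} and \cite[\S3]{krzb}, there is a subspace of $H^0(X,\Omega^1)$ of codimension at most two on which $a_0=0$ and abelian integrals between points of $A$ are computed by the primitive $F_\omega:=\sum_{n\ne0}a_n(\omega)t^n/n$. So there is a subspace $V$ of codimension at most $e:=r+2<g$ such that $F_\omega$ is constant on $\Xi$ for each $\omega\in V$.

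Suppose $m:=n_\rho(\omega)\le M$, where $M\ge1$, and let $\lambda>1$. Since $1\le|1/n|\le n$ for $n\geq1$, we have for $n>M$
$$|a_n/n|(\rho/\lambda)^n\le n\lambda^{M-n}\,|a_m/m|(\rho/\lambda)^m.$$
So, for any constant $c$, every dominant exponent of $F_\omega-c$ at radius $\rho/\lambda$ is at most $O_\lambda(M)$. Symmetrically, if $n_\rho(\omega)\ge-M$, every dominant exponent at radius $\lambda\rho$ is at least $-O_\lambda(M)$. By Newton polygons these estimates bound numbers of zeros. We take $\lambda:=|\varpi|^{-1/3}$, where $\varpi$ is a uniformizer of $\LL$.

First consider one circle $|t|=\rho$. Its $\LL$-points lie in $O_\LL(1)$ discs $|t-t_0|\le|\varpi|\rho$. Apply Lemma \ref{gaps} to the annulus $0<|t-t_0|<\rho$, with $\rho_2$ close to $\rho$. Here all exponents are positive, so some $\omega\in V$ has $n_{\rho_2}(\omega)\le2e+1$ in the coordinate $t-t_0$. Hence each circle carries $O_\LL(e)$ points of $\Xi$.

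Unless $\#\Xi\ll_\LL e$, we may therefore choose $\rho_0<\dots<\rho_3$, each at multiplicative distance at least $\lambda$ from $|\LL^\times|$, so that each region $\rho_i<|t|<\rho_{i+1}$ contains at least $\#\Xi/3-O_\LL(e)$ points of $\Xi$. By Lemma \ref{windows} and the estimates above, one of these regions contains only $O_\LL(e)$.
\end{proof}

\subsection{Functions on the line.}

A \emph{domain} is a set $D=\{s\in\C_p:\alpha<|s-a|<\beta\}$, where $0\le\alpha<\beta\le\infty$, with a chosen center $a\in\KK$. A \emph{monomial} on $D$ is a function $b(s-a)^m$ with $b\in\KK$ and $m\in\Z$. It is \emph{small} if its absolute value is less than $1$ throughout $D$. For $\Phi\in\ofrak[[T_1,\dots,T_l]]$, a function has \emph{type} $\Phi$ on $D$ if it can be written as
$$\mu_0\cdot\Phi(\mu_1,\dots,\mu_l)$$
with monomials $\mu_i$, of which $\mu_1,\dots,\mu_l$ are small. We speak of \emph{unit type} if $\Phi$ is a unit and $\mu_0\ne0$, and of \emph{integral type} if $\mu_0=1$. The type records neither the coefficients nor the exponents of the $\mu_i$.

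A \emph{little disc} of $D$ is a disc $|s-a'|<|p(a'-a)|$ with $a'\in D\cap\KK$. The $\KK$-points of a circle about $a$ in $D$ are covered by $O_\KK(1)$ little discs. A \emph{refinement} of $D$ is a finite family of domains $D'\subseteq D$ covering all but finitely many points of $D\cap\KK$, where each $D'$ either has center $a$ or lies, with its center, in a little disc. Its \emph{size} is the number of domains plus the number of omitted points.

On a member of a refinement, a function of type $\Phi$ has one of finitely many types depending only on $\Phi$, and unit and integral types remain so. This is clear if the center is unchanged. If the new center is $a'$, then $\sigma:=(s-a')/(p(a'-a))$ is small. Taking $0\le m_0<p$ with $m\equiv m_0\pmod p$, we have
$$b(s-a)^m=b(a'-a)^m\cdot(1+p\sigma)^{m_0}\exp\big((m-m_0)\log(1+p\sigma)\big).$$
The last factor is a fixed unit power series over $\Z_p$ in $\sigma$ and the small constant $m-m_0$, which proves the claim. Note that in this case the new $\mu_0$ is constant and the new small monomials have degree $0$ or $1$.

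\begin{lem}\label{prep}
If $H\ne0$ has type $\Phi$ on $D$, then $D$ has a refinement of size $O_{\Phi,\KK}(1)$ on each member of which $H$ has a unit type, taken from a finite list depending only on $\Phi$ and $\KK$.
\end{lem}

\begin{proof}
Let $\mfrak$ be the maximal ideal of $\ofrak[[T]]$. For a subgroup $N\subseteq\Z^l$, sort the terms of $\Phi$ by their exponents modulo $N$, so that $\Phi=\sum_{\gamma\in\Z^l/N}\Phi_\gamma$. The ideal $I$ generated by the $\Phi_\gamma$ is closed and finitely generated, and $I\cap\mfrak^c\subseteq\mfrak I$ for large $c$ by Artin--Rees. So there is a finite set $\Gamma_N\subseteq\Z^l/N$ with
$$\Phi=\sum_{\gamma\in\Gamma_N}\Phi_\gamma U_\gamma,\qquad U_\gamma\in1+\mfrak.$$
Fix such an expression for each $N$.

Let $\mathbf m\in\Z^l$ be the vector of degrees of $\mu_1,\dots,\mu_l$. Start with $N=0$. If two elements of $\Gamma_N$ have the same inner product with $\mathbf m$, adjoin their difference to $N$ and saturate. This raises the rank and keeps $N$ orthogonal to $\mathbf m$. After at most $l$ steps we stop, at one of finitely many subgroups depending only on $\Phi$. Then
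$$H=\sum_{\gamma\in\Gamma_N}\nu_\gamma U_\gamma(\mu_1,\dots,\mu_l),$$
where the $\nu_\gamma:=\mu_0\Phi_\gamma(\mu_1,\dots,\mu_l)$ are monomials of distinct degrees. So $H$ has the same Newton polygon on $D$ as $\sum\nu_\gamma$. There are three consequences.
\begin{enumerate}
\item[(a)] If $H$ has no zero on $D$, then one $\nu_\gamma$ strictly dominates throughout. Factoring it out exhibits a unit type from a finite list.
\item[(b)] The zeros of $H$ lie on boundedly many circles about $a$.
\item[(c)] If $\mathbf m\in\{0,1\}^l$, then $H$ has boundedly many zeros.
\end{enumerate}

By (a) it suffices to find a refinement of bounded size avoiding the zeros. Cut $D$ along the circles in (b), and cover their $\KK$-points by little discs $\Delta$. By (c), applied to $\Delta$ punctured at a point, the set $Z$ of zeros in $\Delta$ has bounded size. Choose a nonempty set $E\subset\Delta\cap\KK$ of bounded size containing a nearest point of $\KK$ to each element of $Z$.

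Let $s\in\Delta\cap\KK$ lie outside $E$, and let $a'\in E$ be nearest to $s$. If $|s-a'|$ is not among the radii $|\zeta-a'|$, $\zeta\in Z$, then $s$ lies in one of the zero-free domains into which these radii cut $\Delta\setminus\{a'\}$. Otherwise the open disc of radius $|s-a'|$ about $s$ is one of boundedly many. It contains no point of $E$, hence no point of $Z$, and we puncture it at one $\KK$-point to obtain a domain.
\end{proof}

We also need to compare functions. The ratio of two functions of unit type has unit type, with leading monomial $\mu_0$, say. If $\mu_0$ is nonconstant, cut along the circle $|\mu_0|=1$ and cover its $\KK$-points by punctured little discs. On each resulting domain, either $\mu_0$ or $1/\mu_0$ is small, or $\mu_0$ is a root of unity of $\KK$ plus a small constant. So the ratio or its inverse has integral type. Doing this for all pairs gives:
\begin{itemize}
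\item[($*$)] Given boundedly many functions with unit types from a finite list, after boundedly many refinements of bounded size there is on each domain one of them, $H_0$, such that all ratios $H/H_0$ have integral types from a finite list.
\end{itemize}

\subsection{Covering the curve.}

\begin{proof}[Proof of Theorem \ref{one}]
All bounds and finite lists below depend only on $k$ and $\delta$. There are $O(1)$ solutions with $xy=0$, since a nonzero polynomial in one variable with at most $k$ terms has $O(1)$ roots in $K$ \cite{lenstra}.

At any other solution, two terms of $f$ have the same absolute value. So, after splitting into at most $k^2$ cases, there are monomial coordinates $(s,u)$ on $\G_m^2$ in which $|u|$ is prescribed. Splitting into $O(1)$ further cases, $u=u_0\exp(p^2z)$ with $u_0\in\KK^\times$ fixed and $|z|\le1$. Thus
$$f=\sum_{i=1}^kb_is^{m_i}\exp(pn_iz),\qquad b_i\in\KK,\quad m_i\in\Z,\quad n_i\in p\Z.$$

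For $0\le j<k$ let $\epsilon_j=z^j+O(z^k)$ be the power series killed by $\prod_i(\partial_z-pn_i)$. For $l\ge k$ its coefficient of $z^l$ is $p^{l-j}j!/l!$ times a universal integer polynomial in the $n_i$. The valuation of this factor is at least $l-k+1-\frac{l-1}{p-1}$, which is positive and tends to infinity. So $\epsilon_j\in z^j+p\Z_p\langle n_1,\dots,n_k,z\rangle$. Since $f$ is killed by the same operator,
$$f=\sum_{j<k}c_j(s)\,\epsilon_j,$$
where each $c_j$ is a Laurent polynomial with at most $k$ terms. The $c_j$ have no common zero $s\ne0$, as $f$ is irreducible of positive genus. So each value of $s$ gives fewer than $k$ solutions with $|z|\le1$, and we may ignore the points omitted by refinements.

Start with the domain $s\ne0$. Apply ($*$) to the terms of each nonzero $c_j$, so that $c_j$ acquires a type. Next apply Lemma \ref{prep} to these $c_j$, and then apply ($*$) to them. We obtain $O(1)$ domains $D$. On each there is a nowhere vanishing $c_{j_0}$ such that $c_j/c_{j_0}=\Phi_j(\mu)$ for all $j$. Here $\mu$ is a tuple of small monomials, in which we include the constants $n_i$. The $\Phi_j\in R:=\ofrak[[T]]$ come from a finite list, and $\Phi_{j_0}=1$.

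The series $\sum_j\Phi_j\epsilon_j$ lies in the $\mfrak$-adic completion of $R[z]$. Modulo $\mfrak$ it is a nonzero polynomial of some degree $d<k$. By Weierstrass preparation it is a unit times a monic $P\in R[z]$ of degree $d$. So in $D\times\{|z|\le1\}$ our curve is given by $P(\mu;z)=0$, and we may assume $d\geq1$. The discriminant of $P(\mu;z)$ has a type from a finite list, and it is not identically zero because $f$ is irreducible. By Lemma \ref{prep} we may refine once more so that it vanishes nowhere.

This piece of the curve is now smooth, and finite \'etale over $D$ of degree $d<p$. Its monodromy group has order prime to $p$. Hence each of its components is an annulus $t^q=s-a$ with $q<k$ \cite[\S6.3]{berkovich}. At points with $s\in\KK$, the coordinate $t$ lies in the compositum $\LL$ of the extensions of $\KK$ of degree less than $k$.

So all but $O(1)$ solutions are smooth points lying on $O(1)$ annuli. If $r\le g-3$, Proposition \ref{annulus} gives $O(r+1)$ solutions. If $g\le r+2$, then \eqref{yyz} gives at most $O(1)+10^{13}(r+2)^8\cdot1.89^r\ll2^r$.
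\end{proof}

\section{Proof of Theorem \ref{two}.}

We assume (V) from now on. The height $h$ of a tuple is the sum of the absolute logarithmic heights of its entries.

\subsection{Fields of general type.}

Say that a finitely generated extension $L/F$ in characteristic zero is \emph{of general type} if the geometric components of a model are. Finite extensions count as being of general type. We use three standard facts.
\begin{enumerate}
\item[(G1)] If $L/F$ is of general type, so is any compositum $LF'/F'$. (Subvarieties through a very general point of a variety of general type are of general type.)
\item[(G2)] If $L'/L$ and $L/F$ are of general type, so is $L'/F$ \cite{viehweg}. With (G1), this shows that a compositum of two extensions of general type is of general type.
\item[(G3)] Being of general type is, like geometric irreducibility and dimension, a constructible condition in families, by invariance of plurigenera \cite{siu}.
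\end{enumerate}

The next lemma is our only use of (V).

\begin{lem}\label{height}
Let $Z\subseteq\mathbb{A}^s_{\Qbar}$ be irreducible, positive-dimensional and of general type, and let $d\ge1$. There are a proper closed $Z_0\subset Z$ and a constant $c$ such that $h(z)\le c(1+h(\theta))$ whenever $[\Q(\theta):\Q]\le d$ and $z\in Z\setminus Z_0$ has coordinates in $\Q(\theta)$.
\end{lem}

\begin{proof}
Otherwise there is a sequence $(z_j,\theta_j)$ with $h(z_j)/(1+h(\theta_j))\to\infty$ such that $(z_j)$ is generic in $Z$, meaning that it eventually leaves every proper closed subset. We may assume that each $\theta_j$ has degree exactly $d$. Let $b_j\in\Q^d$ be the coefficients of its minimal polynomial. Write $z_j=\sum_{i<d}a_{ij}\theta_j^i$, with $a_j=(a_{ij})_i\in\Q^{sd}$. After passing to a subsequence, $(a_j,b_j)$ is generic in a geometrically irreducible variety $Y/\Q$. Let $(a,b)$ be its generic point.

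The polynomial with coefficients $b$ has distinct roots $\theta^{(1)},\dots,\theta^{(d)}$. Let $z^{(l)}$ be the value at $\theta^{(l)}$ of the vector polynomial with coefficients $a$. A polynomial $\phi$ over $\Q$ which vanishes on $Z$ vanishes at all conjugates of all $z_j$, hence at each $z^{(l)}$. If $\phi$ does not vanish on $Z$, then the norm of $\phi(z_j)$ is eventually nonzero, so $\prod_l\phi(z^{(l)})\ne0$. Thus each $z^{(l)}$ is a generic point of a conjugate of $Z$. By (G1) and (G2),
$$\overline{\Q(b)}(a)=\overline{\Q(b)}(z^{(1)},\dots,z^{(d)})$$
is of general type over $\overline{\Q(b)}$.

Replace $Y$ by a smooth projective model on which $b$ is a morphism to $\mathbb{P}^d$. Then $K_Y$ is big on the generic fiber, so $K_Y+b^*\OO(c)$ is big for large $c$. For $A$ ample and $j$ large, this gives $h_A\ll h_{K_Y}+c\,h(b_j)+O(1)$ at the $j$-th point. By (V) it follows that $h(a_j)\ll1+h(b_j)$. Hence $h(z_j)\ll1+h(\theta_j)$, a contradiction.
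\end{proof}

For the next lemma we quote two results on the logarithmic Kodaira dimension $\bar\kappa$.
\begin{itemize}
\item A normal variety with a finite map to a torus has $\bar\kappa\ge0$. If $\bar\kappa=0$, it is itself a torus, and the map is a translate of a homomorphism \cite[Theorem 27]{kawamata}.
\item If $Y\to B$ is proper and surjective with connected fibers, and its generic fiber is of general type, then $\bar\kappa(Y)\ge\dim Y-\dim B+\bar\kappa(B)$ \cite{kp}.
\end{itemize}

\begin{lem}\label{action}
Let $\Omega$ be algebraically closed of characteristic zero, let $L/\Omega$ be finitely generated, and let $u=(u_1,\dots,u_N)\in(L^\times)^N$. Suppose that $L/\Omega(u)$ is of general type, but that $L(u^{1/\ell})/\Omega$ is not of general type for any $\ell\geq1$. Then $L=L_0(t)$ with $t$ transcendental over $L_0\supseteq\Omega$, and $u_i\in L_0^\times t^{a_i}$ with the integers $a_i$ not all zero. Moreover every automorphism of $L/\Omega(u)$ preserves $L_0$ and $L_0t$.
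\end{lem}

\begin{proof}
Choose a smooth projective model $Y$ of $L$ on which $u$ is a morphism to $(\mathbb{P}^1)^N$, and on which the union $D$ of the zeros and poles of the $u_i$ has simple normal crossings. Let $c\geq1$ bound the orders of these zeros and poles.

Suppose that $K_Y+D$ is big. Choose $m$ such that $|m(K_Y+D)-D|$ defines a birational map. Let $Y'\to Y$ be a smooth projective model of $L(u^{1/\ell})$, where $\ell\ge mc$. Along a prime divisor $E\subset Y'$ mapping into $D$, some $u_i$ has nonzero order divisible by $\ell$. So the pullback of $D$ has multiplicity at least $\ell/c\ge m$ along $E$. The pullback of a logarithmic $m$-canonical form has a pole of order at most $m$ along $E$. Hence the sections of $m(K_Y+D)-D$ pull back to regular forms, and $Y'$ is of general type. This is a contradiction.

So $\bar\kappa(Y\setminus D)<\dim Y$. The quoted results, applied to the Stein factorization of the proper map $Y\setminus D\to\G_m^N$, give $\bar\kappa(Y\setminus D)\ge0$. Let $L_0\subset L$ be the function field of the base of the Iitaka fibration of $K_Y+D$, which we may assume is a morphism. Its geometric generic fiber, with $D$ removed, has positive dimension and $\bar\kappa=0$.

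By (G1), $L/L_0(u)$ is of general type. So the same results apply to this fiber. They show that $L/L_0(u)$ is finite, and that the normalization $R$ of $L_0[u^{\pm1}]$ in $L$ becomes the coordinate ring of a torus over $\overline{L_0}$. The $u_i$ generate a subgroup of finite index in its character group $(R\otimes\overline{L_0})^\times/\overline{L_0}^\times$, so Galois acts trivially on that group. By Hilbert's Theorem 90, $R=L_0[t_1^{\pm1},\dots,t_d^{\pm1}]$ with $d\ge1$.

An automorphism of $L/\Omega(u)$ induces a proper birational self-map of $Y\setminus D$. So it preserves the logarithmic pluricanonical forms, hence $L_0$, hence $R$. It acts trivially on $R^\times/L_0^\times$, because it fixes the $u_i$. Now put $t:=t_1$ and replace $L_0$ by $L_0(t_2,\dots,t_d)$.
\end{proof}

\subsection{Elements of negligible height.}

We argue with a sequence of putative counterexamples, which we package in an ultraproduct. Fix a nonprincipal ultrafilter on $\mathbb{N}$, and write $\sZ$, $\sQ$, and so on for ultrapowers. An \emph{internal} set or variety is an ultraproduct of ordinary ones. Let $\Omega$ be the algebraic closure of $\sQ$ in ${}^*\Qbar$. The finite extensions of $\sQ$ in $\Omega$ are the ultraproducts of number fields of bounded degree.

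A variety over $\Omega$ gives an internal variety, represented by varieties of bounded complexity. By (G3), the two meanings of ``general type'' agree for it. Heights on $\Omega$ take values in ${}^*\mathbb{R}$. For $M>0$ infinite,
$$\Omega_M:=\{a\in\Omega:h(a)/M\text{ is infinitesimal}\}$$
is an algebraically closed field.

To study a sequence of points over $\Omega$ we take a second ultrapower $\Omega^{\mathbb{N}}/\mathcal V$, with $\mathcal V$ nonprincipal. ``Almost all $i$'' refers to $\mathcal V$. A sequence $y=(y_i)$ in $\Omega^s$ is a point over this field, and its \emph{locus} is the smallest $\Omega$-variety containing it. The locus is irreducible with function field $\Omega(y)$, and each of its dense open subsets contains almost all $y_i$.

Fix positive infinite numbers $M_1\le M_2\le\cdots$, and put $\Omega^\flat:=\prod_i\Omega_{M_i}/\mathcal V$. Composita below are taken in $\Omega^{\mathbb{N}}/\mathcal V$.

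We use Abramovich's fibered power theorem in its precise form \cite[Theorem 0.1 and \S3.1]{abr}. Let $\mathcal Y\to B$ be a family over $\Qbar$ whose geometric generic fiber $Y$ is irreducible, positive-dimensional and of general type. Then for large $n$ there is a dominant rational map $\mu:\mathcal Y^n_B\dashrightarrow Z$ to a positive-dimensional variety of general type, whose restriction to $Y^n$ is, birationally onto its image, the quotient by the diagonal action of the finite group $\mathrm{Bir}(Y)$.

\begin{prop}\label{small}
For each $i$ let $\theta_i$ be a finite tuple in $\Omega_{M_i}$, with $[\sQ(\theta_i):\sQ]$ bounded. Put $R:=\prod_i\sQ(\theta_i)/\mathcal V$. If $\Omega\subseteq L\subseteq\Omega R$ and $L/\Omega$ is of general type, then $L\subseteq\Omega\,\Omega^\flat$. If all $\theta_i=0$, then $L=\Omega$.
\end{prop}

\begin{proof}
The extension $\Omega R/R$ is Galois with group $\mathrm{Gal}(\Omega/\Omega\cap R)$. By (G2) we may replace $L$ by the compositum of its finitely many conjugates. By Galois descent, $L=\Omega(y)$ for a tuple $y=(y_i)$ in $R$, whose locus $Y$ is defined over $\Omega\cap R$. We may assume $\dim Y>0$. Let $b$ be the coefficients of equations for $Y$ over $\Omega\cap R$. For almost all $i$, both $b$ and $y_i$ have entries in $\sQ(\theta_i)$, and we discard the other $i$.

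View $Y$ as the geometric generic fiber of a family over the $\Qbar$-variety with generic point $b$. Take $n\ge2$, $\mu$ and $Z$ as above, with $Z$ affine and $\mu$ defined over a number field $\Q(\theta_0)$. Take $Z_0$ from Lemma \ref{height}, with $d$ bounding the degree of any field generated over $\sQ$ by $\theta_0$ and $n$ of the tuples $\theta_i$.

We have $\mu(Y^n)\not\subseteq Z_0$, since $b$ is generic and $\mu$ is dominant. A general point of $Y$ has trivial stabilizer in $\mathrm{Bir}(Y)$. As the $y_i$ are dense in $Y$, we can therefore choose $i_1,\dots,i_{n-1}$ so that
$$\mu(b;y_{i_1},\dots,y_{i_{n-1}},\,\cdot\,):Y\dashrightarrow Z_\Omega$$
is birational onto its image and does not land in $Z_0$. Let $z_i$ be its value at $y_i$, and let $z:=(z_i)$. Then $L=\Omega(z)$.

For almost all $i$, the point $z_i$ lies outside $Z_0$ and has coordinates in $\sQ(\theta_0,\theta_{i_1},\dots,\theta_{i_{n-1}},\theta_i)$. For $i>\max_j i_j$ this field has a primitive element in $\Omega_{M_i}$, namely a $\Z$-linear combination of its generators. By Lemma \ref{height}, $z_i$ has coordinates in $\Omega_{M_i}$. This proves the first claim.

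If all $\theta_i=0$, then the degrees and heights of the $z_i$ are bounded by an ordinary constant. By Northcott's theorem they take finitely many values, so $L=\Omega$.
\end{proof}

\begin{lem}\label{split}
If $u\in(\Omega\,\Omega^\flat)^\times$ is an $\ell$-th power in $\Omega\,\Omega^\flat$ for infinitely many $\ell\in\mathbb{N}$, then $u\in\Omega^\times(\Omega^\flat)^\times$.
\end{lem}

\begin{proof}
Both $\Omega$ and $\Omega^\flat$ contain the algebraically closed field $\Omega_\infty:=\bigcup_i\Omega_{M_i}$. They are linearly disjoint over it, as one sees by reading a linear relation coordinate by coordinate. So $u$ is a rational function on a product $Y_1\times Y_2$ of smooth $\Omega_\infty$-varieties, with function fields in $\Omega$ and $\Omega^\flat$ respectively. It becomes an $\ell$-th power on a similar product $Y_1'\times Y_2'$ with $Y_j'\to Y_j$ dominant.

By generic smoothness, each component of $\operatorname{div}(u)$ dominating both factors has multiplicity divisible by $\ell$. So there is no such component, and $u$ is a unit on a product of dense open sets. By Rosenlicht's lemma, it is a product of functions on the two factors.
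\end{proof}

\subsection{The induction.}

An internal variety has \emph{shape} $(n,N)$ if it is the set of $(w,x,\tau)\in W\times\G_m^n\times\G_m^q$ satisfying
\begin{equation}\label{shape}
u_j(w)=x^{e_j}\quad(1\le j\le N),\qquad\tau_j^m=\gamma_j(w)\,x^{e'_j}\quad(1\le j\le q).
\end{equation}
Here $W$ is an affine variety over $\Omega$, possibly reducible, and the $u_j,\gamma_j$ are units on $W$. The numbers $n,N,q\geq0$ and $m\ge1$ are ordinary integers, whereas $e_j,e_j'\in\sZ^n$.

Mordellic points are defined internally, over ${}^*\Qbar$. A Mordellic point remains so on a closed subvariety containing it. Whether a point is Mordellic depends only on a Zariski neighborhood of it.

\begin{prop}\label{induction}
Let $X$ have shape $(n,N)$, and let $F/\sQ$ be finite. Only finitely many Mordellic points of $X$ have coordinates in $F$.
\end{prop}

\begin{proof}
We induct on $n+N$, enlarging $F$ whenever convenient. Suppose that the internal set $\Xi$ of these points is infinite.

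\emph{Case 1: $n=0$.} Then $X$ is a variety over $\Omega$. The locus of a sequence of distinct points of $\Xi$ has positive dimension. It contains Mordellic points, so it is of general type. This contradicts the last assertion of Proposition \ref{small}.

\emph{Case 2: some nonzero $v\in\sZ^n$ has $e_j\cdot v\in\Z$ for all $j$.} We may take $v$ primitive, and then change coordinates by $\mathrm{GL}_n(\sZ)$ so that it is the last basis vector. Now $x_n$ appears in each $x^{e_j}$ with an ordinary exponent. Multiplying the $\tau_j$ by powers of $x_n$, we arrange the same for each $x^{e'_j}$. Absorbing $x_n$ into $W$ exhibits $X$ as having shape $(n-1,N)$, and induction applies.

\emph{Case 3: neither of the above.} The columns of the matrix with rows $e_j$ then form a basis of a lattice in $\sZ^N$ whose shortest nonzero vector has infinite length $\lambda$. Change coordinates so that this basis is Minkowski reduced. Then $\|(e_j\cdot\xi)_j\|\gg\lambda\|\xi\|$ for all $\xi\in{}^*\mathbb{R}^n$, with an ordinary implied constant. Applying this to $\xi=\log|x|_v$ and summing over places $v$ gives
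\begin{equation}\label{expand}
h(x^{e_1},\dots,x^{e_N})\gg\lambda\,h(x).
\end{equation}

\emph{Choosing the points.} Each fiber of $x:X\to\G_m^n$ over an $F$-point has shape $(0,N)$, and so meets $\Xi$ in a finite set. Also $F$ has finitely many roots of unity. So $\Xi$ has an infinite, internally finite subset on which no ratio $x(P)/x(Q)$ with $P\ne Q$ is torsion. These ratios have height $\gg1$ by Northcott and Kronecker. By \eqref{expand},
$$d(P,Q):=h\big(u(P)/u(Q)\big)$$
is a metric on this subset, all of whose nonzero values are infinite.

In a finite metric space of diameter $M>0$, one of the two ends of a diameter is at distance at least $M/2$ from at least half of the points. Select that end, pass to that half, and repeat. Carry this out internally, and list the selected points in reverse order. The list begins with a sequence $P_0,P_1,P_2,\dots$ for which
\begin{equation}\label{spread}
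M_i/2\le d(P_i,P_{i'})\le M_i\qquad(i'<i),
\end{equation}
where $M_1\le M_2\le\cdots$ are infinite. We use these $M_i$ to define $\Omega^\flat$. Translating $x$, and absorbing constants into the $u_j$ and $\gamma_j$, we may assume $x(P_0)=1$. By \eqref{expand} and \eqref{spread}, $x(P_i)$ then has coordinates in $\Omega_{M_i}$.

\emph{Finding a $\G_m$-action.} Replace $W$ by the locus of $(w(P_i))$, and put
$$L:=\Omega(W),\qquad L':=L(\gamma_1^{1/m},\dots,\gamma_q^{1/m}).$$
We check the two hypotheses of Lemma \ref{action} for $L'$.

Let $W'\to W$ be the cover given by $\tau_j^m=\gamma_j$ for all $j$. Each of its components has function field $L'$. The fiber of $X$ over $x(P_i)$ is geometrically isomorphic to the fiber of $u:W'\to\G_m^N$ over $u(P_i)$. If $L'/\Omega(u)$ were not of general type, then by (G3) almost every $P_i$ would lie on a positive-dimensional component of this fiber which is not of general type. So $L'/\Omega(u)$ is of general type.

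Next let $\ell$ be an ordinary multiple of $m$, and put $\theta_i:=x(P_i)^{1/\ell}$. Every vector in $\sZ^n$ is congruent modulo $\ell$ to an ordinary one. So \eqref{shape} shows that each $u_j(P_i)$ is an $\ell$-th power, and each $\gamma_j(P_i)$ an $m$-th power, in $F(\theta_i)$. Hence $L'(u^{1/\ell})\subseteq\Omega R$ in the notation of Proposition \ref{small}.

Suppose that $L'(u^{1/\ell})/\Omega$ is of general type for some $\ell$, and hence for all its multiples. By Proposition \ref{small} and Lemma \ref{split}, there is then $c\in(\Omega^\times)^N$ such that $u(P_i)/c$ has coordinates in $\Omega_{M_i}$ for almost all $i$. For two such indices $i'<i$, the ratio $d(P_i,P_{i'})/M_i$ is infinitesimal, contradicting \eqref{spread}. So Lemma \ref{action} applies, and gives $L'=L_0(t)$.

\emph{Eliminating a monomial.} The finite group $G:=\mathrm{Gal}(L'/L)$ acts on $L_0[t^{\pm1}]$ preserving the grading. Its ring of invariants is $L_1[s^{\pm1}]$, where $L_1:=L_0^G$ and $s$ is a nonzero homogeneous invariant of least positive degree. Thus $L=L_1(s)$, and $u_j\in L_1^\times s^{a_j}$ with the $a_j$ not all zero.

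Each $\gamma_j^{1/m}$ is an eigenvector for $G$. Clear its denominator by an element of $L^\times$, and take a nonzero homogeneous component. This has the same character, so it lies in $L^\times\gamma_j^{1/m}$. Its $m$-th power is a homogeneous invariant. Hence $\gamma_j\in L_1^\times s^{b_j}(L^\times)^m$ for some $b_j\in\Z$.

Now change $W$ birationally, rescale the $\tau_j$ by units on $W$, and change coordinates on $\G_m^N$ by $\mathrm{GL}_N(\Z)$. Almost all $P_i$ survive as Mordellic points. We arrive at $W=W_1\times\G_m$, with $s$ the second coordinate, where
$$u_N=s^a/\eta_0\quad(a\ge1),\qquad\gamma_j=\eta_js^{b_j},$$
and $u_1,\dots,u_{N-1},\eta_0,\dots,\eta_q$ are units on $W_1$. The equations in \eqref{shape} involving $s$ now read $s^a=\eta_0x^{e_N}$ and $\tau_j^m=\eta_js^{b_j}x^{e'_j}$. They imply
$$s^{am}=\eta_0^m\,x^{me_N},\qquad\tau_j^{am}=\eta_j^a\eta_0^{b_j}\,x^{ae'_j+b_je_N}.$$
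Together with $u_j=x^{e_j}$ for $j<N$, these last equations define a variety $X_1$ of shape $(n,N-1)$ over $W_1$. On $X_1$, the two sides of each original equation differ by a root of unity. So $X$ is open and closed in $X_1$, and almost all $P_i$ are Mordellic points of $X_1$. This contradicts the inductive hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
Stratify $\mathbb{A}^n$ by which coordinates vanish. It suffices to treat subvarieties of tori. If the bound fails, take a sequence of counterexamples with $n$, $k$ and $\delta$ fixed and with the number of Mordellic points tending to infinity. Their ultraproduct has infinitely many Mordellic points over a finite extension of $\sQ$. It has shape $(n,k)$ with $q=0$: the $x^{e_j}$ are the monomials that occur, and $W\subseteq\G_m^k$ is cut out by the corresponding linear equations. This contradicts Proposition \ref{induction}.

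Finally, every point of an absolutely irreducible curve of genus at least two is Mordellic.
\end{proof}

\renewcommand{\refname}{References.}
\end{document}
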